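# On Mordell–Weil Groups over Maximal Pro-$p$ Extensions

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Let $K$ be a number field, $p$ a prime, and $S$ a set of rational primes. We write $K_S^{(p)}$ for the maximal pro-$p$ extension of $K$ unramified outside $S$ and infinity. If $p\in S$, this field contains every $\mathbb Z_p$-extension of $K$, and its Galois group is in general far from being $p$-adic analytic. Following Pop [Pop96], a field $L$ is called *large* if $V(L)$ is Zariski dense in every irreducible $L$-variety $V$ having a smooth $L$-point. Algebraic extensions of large fields are large. It is notoriously hard to decide whether a given infinite extension of $\mathbb Q$ is large; see the survey [BF13]. In this article we show, for an arbitrary number field $K$ and an arbitrary finite set $S$, that $K_{S\cup\{p\}}^{(p)}$ is not large for all but finitely many $p$, and never large for $p=3$. We do so by constructing abelian varieties which have only finitely many points over this field.

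The closest earlier results are the following.

**A.** By theorems of Kato [Kat04] and Rohrlich [Roh84], an elliptic curve over $\mathbb Q$ has finite rank over $\mathbb Q(\mu_{m^\infty})$. Such fields are therefore not large. The proof is confined to abelian extensions of $\mathbb Q$.

**B.** Mazur and Rubin [MR18], [MR20] construct infinite extensions of number fields over which a given variety acquires no new points. These extensions are built step by step to suit the variety, and cannot be prescribed in advance.

**C.** Under suitable local hypotheses, the vanishing of a $p$-Selmer group persists in $p$-extensions. This principle goes back to Mazur [Maz72]; see also [Gre99], [Bra14] and [PR24].

To apply **C**, one needs an abelian variety satisfying those hypotheses whose Selmer group vanishes over the given field $K$ at the given prime $p$. Twisting by characters of order $p$, as in **B**, can kill a Selmer group, but it introduces Tamagawa factors divisible by $p$, and **C** then fails. For general $K$ and large $p$, we know of no published result which excludes the largeness even of the cyclotomic $\mathbb Z_p$-extension. We prove the following two theorems.

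**Theorem (1.1)** *Let $K$ be a number field whose normal closure has degree $n$, and put $c=1/(32n)$. There is a constant $p_0(K)$ with the following property. Let $p\ge p_0(K)$ be prime, and let $S_0$ be a finite set of primes containing $p$, with $\prod_{\ell\in S_0}\ell\le \exp(p^c)$. Then there is a set of primes $S\supset S_0$, of density at least $1-p^{-c}$, such that $A(K_S^{(p)})$ is finite for infinitely many pairwise non-isogenous abelian varieties $A/\mathbb Q$.*

**Theorem (1.2)** *Let $K$ be a number field and $S$ any finite set of primes. There are a finite extension $K'/K$ and an elliptic curve $E/K'$ such that $E(K_S'^{(3)})$ is finite.*

A nonzero abelian variety has infinitely many points over a large field, and a compact $3$-adic Lie group has an open normal pro-$3$ subgroup. We therefore obtain:

**Corollary (1.3)** *Let $K$ be a number field and $S$ a finite set of primes.*

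1. *For $p=3$, and for all but finitely many other primes $p$, no pro-$p$ extension of $K$ unramified outside $S\cup\{p\}$ is large.*
2. *No finitely ramified $3$-adic Lie extension of $K$ is large. In particular, the field $K(B[3^\infty])$ is not large, for any abelian variety $B/K$.*

We do not settle the case $p=2$, nor the finitely many primes $p\geq5$ which Theorem (1.1) omits for a given pair $(K,S)$. Theorem (3.3) below gives a criterion, in terms of class groups, which can be tested at any $p\ge5$ prime to the degree and discriminant of the fields involved.

The proof of Theorem (1.1) runs as follows. For a prime $q\equiv1\pmod p$, Mazur's theory of the Eisenstein ideal provides a newform of level $q$ which is reducible modulo a prime $\mathfrak p$ above $p$. We twist the associated abelian variety by a character $\psi$ of order prime to $p$. This gives an abelian variety $A$ and an exact sequence
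$$0\to k(\psi)\to A[\mathfrak p]\to k(\omega\psi)\to0, \tag{1}$$
where $k$ is a finite field and $\omega$ is the mod $p$ cyclotomic character. We bound the Selmer group of $A[\mathfrak p]$ by means of the two outer terms. Over $\mathbb Q$ this is Mazur's Eisenstein descent [Maz77], [Maz79], and we use it in the Galois-cohomological form of Greenberg and Vatsal [GV00, §2]. Their calculation requires $\psi$ to be odd, so that only class groups occur. Over a field with complex places no parity condition is available, and the right-hand term of (1) contributes a large group of units.

We remove the units by the choice of the level. At primes above $q$, Selmer classes have locally trivial image in the cohomology of $k(\omega\psi)$. In exchange, classes coming from $k(\psi)$ are allowed to ramify there. The Selmer group is thus controlled by a class group, together with the kernel and cokernel of the reduction of units modulo $q$. We take the Frobenius at $q$ to be a *complex conjugation*. By Dirichlet's unit theorem, the source and target of this reduction map then agree as Galois modules, up to one copy of the trivial representation. The Chebotarev theorem lets us make the map injective.

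It remains to find a character $\psi$ which misses the class group and is locally nontrivial on $S_0$. We find one by counting among the characters modulo a prime $m$ of size about $p^{1/(8n)}$. The class number of $K(\mu_m)$ is too small for most of these characters to occur in its $p$-class group.

For a simple example of the descent, take $K=\mathbb Q$, $p=5$, $q=11$, and let $\psi$ be the even character attached to $\mathbb Q(\sqrt3)$. This field has class number one, $5$ is inert in it, and $11$ splits. The unit $2+\sqrt3$ reduces to $7$ modulo a prime above $11$, and $7$ is not a fifth power modulo $11$. Theorem (3.3) shows that the twist of $X_1(11)$ by $\psi$ has finitely many points over the maximal pro-$5$ extension of $\mathbb Q$ unramified at the primes $\ell\equiv\pm1\pmod{12}$.

For $p=3$ we replace this construction by a theorem of Bhargava, Klagsbrun, Lemke Oliver and Shnidman [BKLS19], which permits arbitrary local conditions at finitely many primes.

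## 2 Selmer groups in $p$-extensions

Throughout, $p$ is odd, so the archimedean places play no role. Let $F$ be a number field with ring of integers $\mathcal O$, let $\mathfrak p$ be a prime of $\mathcal O$ above $p$, and put $k=\mathcal O/\mathfrak p$. Let $A/K$ be an abelian variety with an embedding $\mathcal O\to \mathrm{End}_K(A)$.

Localize at $\mathfrak p$ and choose a uniformizer $\pi$. Kummer theory for multiplication by $\pi$ then gives an injection $A(M)/\mathfrak pA(M)\to H^1(M,A[\mathfrak p])$ for every extension $M$ of $K$. For a number field $M\supset K$, let $\mathrm{Sel}_{\mathfrak p}(A/M)$ be the group of classes which lie everywhere locally in the Kummer image. If it vanishes, then $A(M)$ is finite and the Shafarevich–Tate group has no $\mathfrak p$-torsion.

We write $G_v\supset I_v$ for decomposition and inertia groups at a prime $v$, and $\mathbb F_v$ for its residue field. If $w\nmid p$, then $A(M_w)$ has an open subgroup which is uniquely $p$-divisible. Hence
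$$\#\big(A(M_w)/\mathfrak pA(M_w)\big)=\#A(M_w)[\mathfrak p],\qquad A(M_w)\otimes_{\mathcal O} F_{\mathfrak p}/\mathcal O_{\mathfrak p}=0. \tag{2}$$

We impose three hypotheses.

1. $A(K)[\mathfrak p]=0$.
2. At each $v\mid p$, the variety $A$ has good reduction $\widetilde A_v$, and $\widetilde A_v(\mathbb F_v)[\mathfrak p]=0$.
3. At each $v\nmid p$, the group $A[\mathfrak p^\infty]^{I_v}$ is divisible.

Let $R_A(K)\subset H^1(K,A[\mathfrak p])$ consist of the classes which are unramified at every $v\nmid p$ and have trivial image in $H^1(K_v,\widetilde A_v[\mathfrak p])$ at every $v\mid p$. This is a residual Selmer group of the kind considered in [GV00, Proposition 2.8]. The next result is the version of principle **C** that we need.

**Proposition (2.1)** *Assume hypotheses 1–3, and assume that $R_A(K)=0$. Let $M/K$ be a finite Galois $p$-extension, and suppose that $A(K_v)[\mathfrak p]=0$ for every $v\nmid p$ which ramifies in $M$. Then $\mathrm{Sel}_{\mathfrak p}(A/M)=0$.*

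*Proof.* We repeatedly use the fact that a finite $p$-group acting on a nonzero $\mathbb F_p$-vector space has a nonzero fixed vector. Put $P=\mathrm{Gal}(M/K)$. Hypothesis 1 gives $A(M)[\mathfrak p]=0$, so restriction is an isomorphism
$$H^1(K,A[\mathfrak p])\cong H^1(M,A[\mathfrak p])^P .$$
If the Selmer group is nonzero, it therefore contains the restriction $\xi_M$ of a nonzero class $\xi\in H^1(K,A[\mathfrak p])$. We show that $\xi\in R_A(K)$. Let $v$ be a prime of $K$ and $w$ a prime of $M$ above it.

Suppose that $v\nmid p$ is unramified in $M$, so that $I_w=I_v$. By (2), the class $\xi_M$ dies in $H^1(M_w,A[\mathfrak p^\infty])$. The kernel of
$$H^1(I_v,A[\mathfrak p])\to H^1(I_v,A[\mathfrak p^\infty])$$
is $A[\mathfrak p^\infty]^{I_v}/\pi$, which vanishes by hypothesis 3. Thus $\xi$ is unramified at $v$.

Suppose that $v\nmid p$ ramifies in $M$. Then $A(K_v)[\mathfrak p]=0$, and hence $A(M_w)[\mathfrak p]=0$. By (2), $\xi_M$ is trivial at $w$. Restriction from $K_v$ to $M_w$ is injective on $H^1$, so $\xi$ is trivial at $v$.

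Finally let $v\mid p$. Hypothesis 2 gives $\widetilde A_v(\mathbb F_w)[\mathfrak p]=0$. The finite group $\widetilde A_v(\mathbb F_w)$ therefore has trivial quotient modulo $\mathfrak p$. Since the Kummer map commutes with reduction, $\xi_M$ has trivial image in $H^1(M_w,\widetilde A_v[\mathfrak p])$. Restriction from $K_v$ to $M_w$ is injective for this module, because it has no $G_w$-invariants. So $\xi$ satisfies the condition at $v$.

Thus $\xi\in R_A(K)=0$, a contradiction. ∎

Our varieties will be twists. Let $B/K$ have multiplication by $\mathcal O$, and let $\psi:G_K\to\mathcal O^\times$ have finite order. We write $B\otimes\psi$ for the form of $B$ on whose points $\sigma\in G_K$ acts by $\psi(\sigma)\sigma$.

**Lemma (2.2)** *Let $A=B\otimes\psi$. Assume that $\psi$ has order prime to $p$ and is ramified at some prime $v\nmid p$ of good reduction for $B$. Then $A(L)_{\mathrm{tors}}$ is finite for every Galois pro-$p$ extension $L/K$.*

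*Proof.* Let $r$ be the residue characteristic of $v$. The groups $I_v$ and $I_v\cap G_L$ have the same image under $\psi$. So some $\sigma\in I_v\cap G_L$ has $\psi(\sigma)=\zeta\ne1$. This element acts as $\zeta$ on the torsion of $A$ of order prime to $r$. The prime-to-$r$ torsion of $A(L)$ therefore lies in the finite kernel of $1-\zeta$.

If $A(L)[r^\infty]$ were infinite, then $T_r(A)^{G_L}$ would be nonzero. The group $\mathrm{Gal}(L/K)$ acts on this lattice through a finite quotient, since $r\neq p$. Then $A$ would have infinite torsion over a number field, which is impossible. ∎

## 3 Abelian varieties with trivial Selmer group

Until the last subsection we assume that $p\ge5$.

### Eisenstein quotients

**Lemma (3.1)** *Let $q\equiv1\pmod p$ be prime, and let $d\geq 1$. There are a number field $F\supset\mu_d$, a prime $\mathfrak p\mid p$ of $\mathcal O$, and an abelian variety $B/\mathbb Q$ with multiplication by $\mathcal O$, such that:*

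1. *$B$ has good reduction away from $q$, and purely toric reduction at $q$.*
2. *There is an exact sequence of $k[G_{\mathbb Q}]$-modules $0\to k\to B[\mathfrak p]\to k(\omega)\to0$.*
3. *Reduction modulo $p$ maps the submodule $k$ isomorphically onto $\widetilde B_p[\mathfrak p]$.*
4. *$B[\mathfrak p]^{I_q}=k$, and $B[\mathfrak p^\infty]^{I_q}$ is divisible.*

*Proof.* The Eisenstein ideal in the Hecke algebra of $J_0(q)$ has index equal to the numerator of $(q-1)/12$ [Maz77, II, Proposition 9.7]. There is therefore a newform $f=\sum a_je^{2\pi ijz}$ of weight $2$ on $\Gamma_0(q)$, and a prime above $p$ in its coefficient field, modulo which $a_\ell\equiv1+\ell$ for all primes $\ell\ne q$. Adjoin $\mu_d$ to the coefficient field to obtain $F$, and choose $\mathfrak p$ above this prime.

After an isogeny, the abelian variety $A_f$ has multiplication by the full ring of integers $\mathcal O_f$ of the coefficient field. Put $B=A_f\otimes_{\mathcal O_f}\mathcal O$. It is isogenous to a power of $A_f$, so it inherits property 1 from $J_0(q)$.

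The representation $V_{\mathfrak p}(B)$ is two-dimensional and irreducible, and its reduction has constituents $1$ and $\omega$. By Ribet's lemma [Rib76, Proposition 2.1], it contains a stable lattice whose reduction is a *nonsplit* extension of $k(\omega)$ by $k$. After an $\mathcal O$-linear isogeny we may assume that this lattice is $T_{\mathfrak p}(B)$. This gives property 2.

Since $p>2$, a finite flat commutative group scheme of $p$-power order over $\mathbb Z_p$ is determined by its generic fibre [Ray74]. Hence the closure of $k$ in the group scheme $B[\mathfrak p]$ is constant, and the quotient is of multiplicative type. This gives property 3. It also shows that the sequence splits over $\mathbb Q_p$, the kernel of reduction being a complement to $k$.

Suppose that $I_q$ acts trivially on $B[\mathfrak p]$. The extension class in $H^1(\mathbb Q,k(\omega^{-1}))$ is then nonzero and everywhere unramified. So $\omega^{-1}=\omega^{p-2}$ occurs in the $p$-class group of $\mathbb Q(\mu_p)$. By Herbrand's theorem [Was97, Theorem 6.17], $p$ divides the numerator of the Bernoulli number $B_2=1/6$, which is absurd. Thus $B[\mathfrak p]^{I_q}=k$.

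By semistability, $I_q$ acts on $T_{\mathfrak p}(B)$ through a procyclic group with a unipotent generator $\tau$. Choose $e_2$ so that $e_1=(\tau-1)e_2$ is nonzero modulo $\mathfrak p$. Then $e_1,e_2$ is a basis, and $B[\mathfrak p^\infty]^{I_q}=(F_{\mathfrak p}/\mathcal O_{\mathfrak p})e_1$ is divisible. ∎

### The choice of the level

Let $N/\mathbb Q$ be a finite Galois extension with group $G$. Assume that $p$ divides neither $\#G$ nor the discriminant $d_N$. Put $U=\mathcal O_N^\times\otimes\mathbb F_p$. We call a prime $q\equiv1\pmod p$ *admissible* if it is unramified in $N$ and the reduction map
$$r_q:U\to(\mathcal O_N/q)^\times\otimes\mathbb F_p$$
is injective, with $G$ acting trivially on its cokernel.

**Lemma (3.2)** *The admissible primes contain a set of positive density.*

*Proof.* Let $\iota\in G$ be a complex conjugation, and let $e\le2$ be its order. By the unit theorem, $(\mathcal O_N^\times\otimes\mathbb Q)\oplus\mathbb Q\cong\mathbb Q[G/\langle\iota\rangle]$. Since $p\nmid\#G$ and $\mu_p\not\subset N$, it follows that
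$$U\oplus\mathbb F_p\cong\mathbb F_p[G/\langle\iota\rangle]. \tag{3}$$

As $p$ is unramified in $N$, we may identify $G$ with $\mathrm{Gal}(N(\mu_p)/\mathbb Q(\mu_p))$. The right side of (3) is self-dual, so $U^*=\mathrm{Hom}(U,\mu_p)$ is a quotient of it. Hence $U^*$ is generated over $\mathbb F_p[G]$ by an element $\lambda$ fixed by $\iota$.

Let $\Omega$ be obtained from $N(\mu_p)$ by adjoining the $p$-th roots of all units of $N$. It is Galois over $\mathbb Q$. The degree of $N(\mu_p)/N$ is prime to $p$, so Kummer theory gives $\mathrm{Gal}(\Omega/N(\mu_p))=U^*$. Since $p\nmid\#G$, we have
$$\mathrm{Gal}(\Omega/\mathbb Q(\mu_p))\cong U^*\rtimes G .$$
By the Chebotarev theorem, a positive density of primes $q$ are unramified in $\Omega$ and have a prime above them with Frobenius $(\lambda,\iota)$. We show that such a $q$ is admissible.

Certainly $q\equiv1\pmod p$. The corresponding prime $\mathfrak q$ of $N$ has decomposition group $\langle\iota\rangle$ in $G$, and its Frobenius in $\Omega/N$ is $(\lambda,\iota)^e=\lambda^e$. For $g\in G$, a unit $u$ is therefore a $p$-th power modulo $g\mathfrak q$ exactly when $\lambda(g^{-1}u)=1$. The conjugates of $\lambda$ span $U^*$, so $r_q$ is injective.

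The element $\iota$ acts on $\mathbb F_{\mathfrak q}^\times\otimes\mathbb F_p$ as multiplication by $q$, that is, trivially. So the target of $r_q$ is isomorphic to $\mathbb F_p[G/\langle\iota\rangle]$. By (3), the cokernel is the trivial module $\mathbb F_p$. ∎

### The descent

Now let $K\subset N$ be a subfield such that $\Delta=\mathrm{Gal}(N/K)$ is abelian. Let $\psi:\Delta\to\overline{\mathbb F}_p^\times$ be a character of order $d$. Denote by $L_\psi$ the maximal pro-$p$ extension of $K$ which is unramified at every prime $v$ with $\psi|_{G_v}=1$.

Given $B$ as in Lemma (3.1), fix an embedding $k\subset\overline{\mathbb F}_p$. Reduction identifies the $d$-th roots of unity in $\mathcal O$ with those in $\overline{\mathbb F}_p$. We may thus regard $\psi$ as taking values in $\mathcal O^\times$.

**Theorem (3.3)** *Assume that $p\geq 5$, that $p\nmid [N:\mathbb Q]\,d_N$, and that*

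*(a) $\psi$ is ramified at some finite prime, and $\psi|_{G_v}\ne1$ for every $v\mid p$;*

*(b) neither $\psi$ nor $\psi^{-1}$ occurs in $\mathrm{Cl}(N)\otimes\overline{\mathbb F}_p$.*

*Let $q$ be admissible, let $B$ have the properties in Lemma (3.1), and put $A=B\otimes\psi$. Then $\mathrm{Sel}_{\mathfrak p}(A/M)=0$ for every finite Galois extension $M/K$ in $L_\psi$, and $A(L_\psi)$ is finite.*

*Proof.* Twisting property 2 of Lemma (3.1) gives the sequence (1). Note that $\psi$ is unramified at the primes above $p$ and $q$.

We first check the hypotheses of section 2. The characters $\psi$ and $\omega\psi$ of $G_K$ are nontrivial, the second because it is ramified above $p$. This gives hypothesis 1. For $v\mid p$, the variety $A$ has good reduction and $\widetilde A_v[\mathfrak p]\cong k(\psi)$, so hypothesis 2 follows from (a). For $v\nmid pq$, the group $A[\mathfrak p^\infty]^{I_v}$ is zero or all of $A[\mathfrak p^\infty]$, according as $\psi$ is ramified or not. For $v\mid q$ we have $I_v=I_q$, and Lemma (3.1) applies. Thus hypothesis 3 holds.

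We now prove that $R_A(K)=0$. Let $\xi\in R_A(K)$, and let $\xi'$ be its image in $H^1(K,k(\omega\psi))$. Since $p\nmid\#\Delta$, restriction and Kummer theory identify this group with the $\psi^{-1}$-eigenspace of $N^\times\otimes k$.

The class $\xi'$ is unramified away from $p$, so its valuations vanish at all primes of $N$ not above $p$. For $v\mid p$, its valuations at the primes above $v$ form an element of the $\psi^{-1}$-eigenspace of $k[\Delta/\Delta_v]$, where $\Delta_v$ is the decomposition group. This eigenspace is zero by (a). So all valuations of $\xi'$ vanish.

The subgroup of $N^\times\otimes\mathbb F_p$ on which all valuations vanish is an extension of $\mathrm{Cl}(N)[p]$ by $U$. The modules $\mathrm{Cl}(N)[p]$ and $\mathrm{Cl}(N)/p$ have the same constituents. Hence (b) shows that $\xi'\in U\otimes k$.

At a prime $v\mid q$, the class $\xi$ is unramified, so it comes from $H^1(G_v/I_v,A[\mathfrak p]^{I_v})$. But $A[\mathfrak p]^{I_v}=k(\psi)$ maps to zero in $k(\omega\psi)$. Therefore $\xi'$ is locally trivial at every prime above $q$, and $r_q(\xi')=0$. As $q$ is admissible, $\xi'=0$.

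It follows that $\xi$ is the image of a class $\xi''\in H^1(K,k(\psi))$. We regard $\xi''$ as a $\Delta$-equivariant homomorphism $G_N^{\mathrm{ab}}\to k(\psi)$. Let $w$ be a prime of $N$. If $w\nmid pq$, then $I_w$ acts trivially on $A[\mathfrak p]$, so $\xi''$ is unramified at $w$ because $\xi$ is. If $w\mid p$, then $\xi''$ is trivial at $w$, because $k(\psi)$ maps isomorphically to the $\mathfrak p$-torsion of the reduction. Ramification above $q$ is necessarily tame. So $\xi''$ factors through the ray class group $\mathrm{Cl}_q(N)$.

Now consider the exact sequence
$$\mathrm{coker}(r_q)\to \mathrm{Cl}_q(N)\otimes\mathbb F_p\to \mathrm{Cl}(N)\otimes\mathbb F_p\to0 .$$
The character $\psi$ does not occur in the first term, since $q$ is admissible and $\psi\ne1$. It does not occur in the last term, by (b). Hence $\xi''=0$, and so $R_A(K)=0$.

Let $M/K$ be a finite Galois extension in $L_\psi$, and let $v\nmid p$ ramify in $M$. Then $\psi|_{G_v}\ne1$. Also $\#\mathbb F_v\equiv1\pmod p$, since $K_v$ has a ramified Galois $p$-extension. Both constituents of $A[\mathfrak p]$ therefore restrict to the nontrivial character $\psi$ of $G_v$, and $A(K_v)[\mathfrak p]=0$. Proposition (2.1) gives $\mathrm{Sel}_{\mathfrak p}(A/M)=0$. Thus $A(L_\psi)$ is a torsion group, and it is finite by Lemma (2.2). ∎

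**Remark (3.4)** The field $L_\psi$ contains every $\mathbb Z_p$-extension of $K$. The $\mathfrak p$-primary Selmer group of $A$ vanishes over each of them, so its Iwasawa invariants are $\lambda=\mu=0$. No condition on the signature of $K$ or the parity of $\psi$ is involved.

### The choice of the character

We now prove Theorem (1.1). Replacing $K$ by its normal closure only enlarges $K_S^{(p)}$, so assume that $K/\mathbb Q$ is Galois of degree $n$. In what follows, "large" means larger than a constant depending only on $K$.

Put $x=p^{4c}=p^{1/(8n)}$ and $s=\#S_0$. The hypothesis on $S_0$ gives $s\le2p^c$. Consider the positive integer
$$D=|d_K|\prod_{\ell\in S_0}\Big(\ell\prod_{j=1}^{4s}(\ell^{nj}-1)\Big).$$
We have
$$\log D\le\log|d_K|+(1+16ns^2)\,p^c\le\log|d_K|+65n\,p^{3c}.$$
By the prime number theorem, the product of the primes in $(x,2x]$ has logarithm asymptotic to $p^{4c}$. For large $p$ there is therefore a prime $m\in(x,2x]$ not dividing $D$. This prime is unramified in $K$ and does not lie in $S_0$. Moreover, $\ell^n$ has order greater than $4s$ modulo $m$ for every $\ell\in S_0$.

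Take $N=K(\mu_m)$, so that $\Delta=(\mathbb Z/m)^\times$ and
$$[N:\mathbb Q]=n(m-1),\qquad |d_N|=|d_K|^{m-1}m^{n(m-2)}.$$
For large $p$ we have $m<p$, and neither of these numbers is divisible by $p$. There are $m-1$ characters $\psi:\Delta\to\overline{\mathbb F}_p^\times$. We discard three sets of them.

First, discard those with $\psi(\ell)^n=1$ for some $\ell\in S_0$. Each $\ell$ accounts for fewer than $(m-1)/4s$ characters, so fewer than $(m-1)/4$ are lost.

Second, discard those violating condition (b). Their number is at most twice the $p$-rank of $\mathrm{Cl}(N)$, hence at most $2\log h_N/\log p$. By Minkowski's theorem, every ideal class contains an integral ideal of norm at most $|d_N|^{1/2}$. Consequently
$$h_N\le|d_N|\,\zeta_N(2)\le|d_N|\,2^{[N:\mathbb Q]}.$$
The number of characters lost is thus at most
$$2(m-1)\,\frac{\log|d_K|+n\log(4x)}{\log p}=(m-1)\left(\frac14+\frac{2\log(4^n|d_K|)}{\log p}\right).$$

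Third, discard those of order at most $\sqrt m/2$. Since $\Delta$ is cyclic, there are at most $m/4$ of these.

For large $p$, some character $\psi$ survives. Let $S$ be the set of primes $\ell\ne m$ with $\psi(\ell)^n\ne1$. It contains $S_0$, and its complement has density at most
$$2n/\sqrt m\le2np^{-2c}\le p^{-c}.$$
The residue degree of a prime $v$ of $K$ divides $n$. So $\psi|_{G_v}\ne1$ whenever $v$ lies above a prime of $S$, and in particular when $v\mid p$. It follows that $K_S^{(p)}\subset L_\psi$. Finally, $\psi$ is ramified at the primes above $m$, so (a) holds.

Theorem (3.3) now shows that $A(K_S^{(p)})$ is finite for every admissible $q$. The variety $A=B\otimes\psi$ is defined over $\mathbb Q$, because $\psi$ is a Dirichlet character. There are infinitely many admissible primes by Lemma (3.2). They give non-isogenous varieties, since $q$ is the only prime at which $A$ fails to have potentially good reduction. This proves Theorem (1.1). ∎

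### The prime 3

For an isogeny $\phi:E\to E'$ over a number field $K$ and a place $v$, put
$$c_v(\phi)=\frac{\#\big(E'(K_v)/\phi E(K_v)\big)}{\#E(K_v)[\phi]},\qquad c(\phi)=\prod_v c_v(\phi).$$
For $t\in K^\times/K^{\times2}$, let $\phi_t:E_t\to E'_t$ denote the quadratic twist. Order the classes $t$ by the product of the norms of the primes at which $t$ has odd valuation.

**Theorem (3.5) ([BKLS19], Theorem 2.1)** *Suppose that $\phi$ has degree $3$. Let $\Sigma$ be a nonempty subset of $K^\times/K^{\times2}$ defined by finitely many local conditions. Then the average order of $\mathrm{Sel}_{\phi_t}(E_t/K)$ for $t\in\Sigma$ is one more than the average of $c(\phi_t)$.*

The authors deduce that at least half of the twists of certain CM curves have rank zero [BKLS19, Theorem 2.7]. We use the same curves, with local conditions adapted to Proposition (2.1).

*Proof of Theorem (1.2).* We may assume that $3\in S$. Let $\mathcal O=\mathbb Z[\sqrt{-2}]$, $\pi=1+\sqrt{-2}$ and $\mathfrak p=(\pi)$, so that $3\mathcal O=\mathfrak p\overline{\mathfrak p}$. Enlarge $K$ so that there is an elliptic curve $E/K$ with $\mathrm{End}_K(E)=\mathcal O$, with good reduction everywhere, and with $E[3]\subset E(K)$. Embed $\mathcal O$ in $K$ through its action on the Lie algebra of $E$.

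Fix a prime $v_0$ of $K$ not above $S$. Let $\Sigma$ consist of the classes $t$ whose quadratic character $\psi_t$ is ramified at $v_0$, and is unramified and nontrivial at every prime above $S$. This set is nonempty by weak approximation.

Take $\phi=\pi$. For every $t$ and every place $v$ we have $c_v(\phi_t)=|\pi|_v^{-1}$, with the normalized absolute value. At a finite place this holds because $\pi$ locally multiplies Haar measure on the compact group $E_t(K_v)$ by $|\pi|_v$. At a complex place both sides equal $1/3$. The product formula gives $c(\phi_t)=1$. By Theorem (3.5), the average order of $\mathrm{Sel}_{\mathfrak p}(E_t/K)$ over $\Sigma$ is $2$. These orders are powers of $3$, so the Selmer group vanishes for some $t\in\Sigma$. Fix such a $t$, and put $A=E_t$ and $\psi=\psi_t$.

We have $A[\mathfrak p]\cong\mathbb F_3(\psi)$, which gives hypothesis 1. The curve $A$ has good reduction above $3$. The group $\widetilde A_v[\mathfrak p]$ is zero for $v\mid\mathfrak p$, and is isomorphic to $A[\mathfrak p]$ for $v\mid\overline{\mathfrak p}$. This gives hypothesis 2. At $v\nmid3$, inertia acts on $A[\mathfrak p^\infty]$ through $\psi$, which gives hypothesis 3.

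We claim that the local conditions defining $R_A(K)$ are the Kummer images. At $v\nmid3$, the Kummer image consists of unramified classes, as in the proof of Proposition (2.1), and both groups have order $\#A(K_v)[\mathfrak p]$. At $v\mid3$ we have $A(K_v)[\mathfrak p]=0$, so the Kummer image has order $|\pi|_v^{-1}$. For $v\mid\overline{\mathfrak p}$ it is therefore zero, as is the condition defining $R_A(K)$. For $v\mid\mathfrak p$ it has order $3^{[K_v:\mathbb Q_3]}$. Since $\mu_3\subset K$ and $\psi|_{G_v}\neq1$, the groups $H^0$ and $H^2$ of $A[\mathfrak p]$ over $K_v$ vanish. The local Euler characteristic formula then shows that the Kummer image is all of $H^1(K_v,A[\mathfrak p])$, which is again the condition defining $R_A(K)$.

Thus $R_A(K)=\mathrm{Sel}_{\mathfrak p}(A/K)=0$. Moreover $A(K_v)[\mathfrak p]=0$ at every prime above $S$. By Proposition (2.1), the group $A(K_S^{(3)})$ is torsion. It is finite by Lemma (2.2), applied at $v_0$. ∎

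## References

[BF13] L. Bary-Soroker and A. Fehm, *Open problems in the theory of ample fields*, Sémin. Congr. 27 (2013); arXiv:1106.1310.

[BKLS19] M. Bhargava, Z. Klagsbrun, R. Lemke Oliver and A. Shnidman, *3-isogeny Selmer groups and ranks of abelian varieties in quadratic twist families over a number field*, Duke Math. J. 168 (2019); theorem numbers as in arXiv:1709.09790.

[Bra14] J. Brau, *Selmer groups of elliptic curves in degree $p$ extensions*, arXiv:1401.3304.

[Gre99] R. Greenberg, *Iwasawa theory for elliptic curves*, in Lecture Notes in Math. 1716, Springer, 1999.

[GV00] R. Greenberg and V. Vatsal, *On the Iwasawa invariants of elliptic curves*, Invent. Math. 142 (2000).

[Kat04] K. Kato, *$p$-adic Hodge theory and values of zeta functions of modular forms*, Astérisque 295 (2004).

[Maz72] B. Mazur, *Rational points of abelian varieties with values in towers of number fields*, Invent. Math. 18 (1972).

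[Maz77] B. Mazur, *Modular curves and the Eisenstein ideal*, Publ. Math. IHÉS 47 (1977).

[Maz79] B. Mazur, *On the arithmetic of special values of $L$ functions*, Invent. Math. 55 (1979).

[MR18] B. Mazur and K. Rubin, *Diophantine stability*, with an appendix by M. Larsen, Amer. J. Math. 140 (2018).

[MR20] B. Mazur and K. Rubin, *Big fields that are not large*, Proc. Amer. Math. Soc. Ser. B 7 (2020).

[Pop96] F. Pop, *Embedding problems over large fields*, Ann. of Math. 144 (1996).

[PR24] S. Pathak and A. Ray, *Rank stability of elliptic curves in certain non-abelian extensions*, arXiv:2401.13582.

[Ray74] M. Raynaud, *Schémas en groupes de type $(p,\dots,p)$*, Bull. Soc. Math. France 102 (1974).

[Rib76] K. Ribet, *A modular construction of unramified $p$-extensions of $\mathbb Q(\mu_p)$*, Invent. Math. 34 (1976).

[Roh84] D. Rohrlich, *On $L$-functions of elliptic curves and cyclotomic towers*, Invent. Math. 75 (1984).

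[Was97] L. Washington, *Introduction to Cyclotomic Fields*, 2nd ed., Springer, 1997.
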